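\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A contraction theorem for log-concave sources]
{A dimension-free contraction theorem for arbitrary log-concave source measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every isotropic log-concave measure on $\R^d$ can be transported
exactly onto the uniform measure on a unit cube of dimension $(1-\eps)d$ by a
mapping whose Lipschitz constant depends only on $\eps$. The same holds for every
uniformly log-concave target of this dimension, up to an error $e^{-d}$ whose
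exponential order cannot be improved. Unlike the Caffarelli contraction theorem and
its Sobolev versions due to Kolesnikov, these results require no smoothness of the
source, and they apply to all convex bodies. They strengthen the slicing theorem,
which is used in the proof. The main step is a pointwise dimension-free estimate
for the second differences of the potential of a suitable marginal.
\end{abstract}

\maketitle

\section{Introduction}

Consider probability measures $\mu=e^{-V}dx$ and $\nu=e^{-W}dx$ on $\R^d$, where
$D^2W\ge K\cdot\Id$ and $K>0$, and let $\nabla\Phi$ be the optimal transportation
of $\mu$ onto $\nu$. The contraction theorem of Caffarelli \cite{Caf} states that
\begin{equation}\label{caf}
D^2V\le \Id \quad\Longrightarrow\quad \|\nabla\Phi\|_{Lip}\le K^{-1/2}.
\end{equation}
Kolesnikov \cite{Kol} showed that a weaker assumption on the source still gives a
dimension-free estimate, with a Sobolev norm in place of the Lipschitz norm:
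\begin{equation}\label{kol}
K\int\|D^2\Phi\|_{HS}^2\,d\mu\le \mathcal I_\mu:=\int|\nabla V|^2\,d\mu .
\end{equation}
Neither result says anything about the uniform measure on a convex body, whose
Fisher information is infinite. In this paper we show that for log-concave sources
one can drop smoothness altogether and keep the Lipschitz conclusion, provided that
a small proportion of the dimensions is given up.

A measure is called isotropic if it has mean zero and covariance $\Id$. Let $\mu$
be any isotropic log-concave measure on $\R^d$, where $d\ge256/\eps^2$, and let
$m\le(1-\eps)d$. We construct a mapping $T:\R^d\to[0,1]^m$ such that
\begin{equation}\label{main}
\mu\circ T^{-1}=\lambda_m,\qquad \|T\|_{Lip}\le e^{C/\eps^2}.
\end{equation}
Here $\lambda_m$ is the Lebesgue measure on $[0,1]^m$ and $C$ is an absolute
constant. Thus every isotropic convex body of large dimension $d$ carries
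$\lfloor 0.99\,d\rfloor$ random variables which are \emph{exactly} independent,
exactly uniform on $[0,1]$, and jointly Lipschitz with an absolute constant.
Moreover, for every $K$-uniformly log-concave measure $\nu$ on $\R^m$ we construct
$T:\R^d\to\R^m$ such that
\begin{equation}\label{main2}
\mu\circ T^{-1}\le(1+e^{-d})\,\nu,\qquad \|T\|_{Lip}\le e^{C/\eps^2}K^{-1/2}.
\end{equation}

Let us compare these statements with earlier work. There are many extensions of
\eqref{caf}. Some concern the optimal mapping (see \cite{Gw1}, \cite{Gw2} for
recent results), and others concern the heat flow mapping of Kim and E.~Milman
\cite{KM} (see \cite{MS}, \cite{FMS}, \cite{BP}, \cite{St}). The closest one to
our setting is \cite[Theorem 3]{MS}, where the heat flow sends a measure with
$D^2V\le\Id$ onto the Gaussian measure. In these works the target may be rough,
but the regularity of the source is an assumption. To our knowledge, no
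dimension-free result was known for a general log-concave source.

The second related subject is the slicing theorem of Klartag and Lehec \cite{KL}.
Since a Lipschitz mapping sends balls into balls, \eqref{main} with $\eps=1/2$
implies
\begin{equation}\label{sb}
\mu\bigl(B(x,t\sqrt d)\bigr)\le (Ct)^{\lfloor d/2\rfloor},\qquad x\in\R^d,\ t>0 .
\end{equation}
By a result of Dafnis and Paouris \cite{DP} (see also \cite{Biz}), such a bound
for all isotropic log-concave measures is equivalent to the slicing theorem. So
\eqref{main} is a transport form of that theorem: the comparison of volumes is
realized by a measure-preserving Lipschitz mapping. We use the slicing theorem and
do not give a new proof of it. The recently proved Kannan--Lov\'asz--Simonovits
conjecture (see \cite{BKL}) is not used.

Finally, for Gaussian $\nu$ one can read \eqref{main2} as a nonlinear central
limit theorem for convex sets. The results of Klartag \cite{Kl} and of Eldan and
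Klartag \cite{EK} give linear images of dimension $d^{c}$ which are Gaussian up to
an error $d^{-c}$. Lipschitz images reach the dimension $(1-\eps)d$ and the error
$e^{-d}$, both in total variation and in relative entropy.

Our mappings are not optimal ones, and we do not know whether \eqref{main} holds
with $m=d$ and an absolute constant.

Section 2 explains the idea and Section 3 contains the precise statements. In
Sections 4 and 5 we prove integral and pointwise regularity estimates for
marginals. The mappings are constructed in Section 6. In Section 7 we return to
\eqref{kol} and to transportation inequalities.

\section{Heuristic proof}

This section is only a guide; the proofs do not depend on it. Throughout the paper
we write
$$
\delta_hV(y)=V(y+h)+V(y-h)-2V(y).
$$
We look for a marginal $f=e^{-V}$ of $\mu$ with $\delta_hV(y)\le1$ for all
$|h|\le c$, at every point where $f$ is not exponentially small.

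Let $X,X'$ be independent with law $\mu=g\,dx$. Given the midpoint $(X+X')/2=z$,
the vector $(X-X')/2$ has density proportional to
$$
K_z(h)=g(z+h)\,g(z-h).
$$
For a convex body, $K_z$ is a multiple of the indicator of a centered Macbeath
region. If the potential of the marginal in a direction $\theta$ has a sharp
corner, then $K_z$ is thin in the direction $\theta$ for typical $z$ above this
corner. By the Busemann intersection inequality, a function of given height and
integral is thin only in an exponentially small set of directions. The argument
works equally well in the tails, because multiplying $g$ by the exponential of a
linear function does not change the shape of $K_z$. So a random marginal is regular
outside a set $Z$ of exponentially small volume.

A Lipschitz estimate does not tolerate an exceptional set, and we remove $Z$ by
projecting once more. A random affine subspace of proportional dimension through a
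given point meets $Z$ in a set of exponentially small volume, except with very
small probability. This probability is small enough to treat all parallel
subspaces at once.

It remains to deal with the far tails. We wrap the marginal around a torus, where
the tails are negligible at every point in comparison with the bulk. The heat flow
then transports the wrapped measure onto the uniform one.

\section{Main result}

The letters $C,c$ denote positive absolute constants, which may change from line
to line. We write $|A|$ for the volume of $A$ in the appropriate dimension. A
measure $e^{-W}dx$ is $K$-uniformly log-concave if $W-\frac K2|x|^2$ is convex.

\begin{theorem}\label{mr}
Let $0<\eps\le1/2$, $d\ge256/\eps^2$ and $1\le m\le(1-\eps)d$. Let $\mu$ be an
isotropic log-concave probability measure on $\R^d$.
\begin{itemize}
\item[1)] There is a mapping $T:\R^d\to[0,1]^m$ with
$\|T\|_{Lip}\le e^{C/\eps^2}$ and $\mu\circ T^{-1}=\lambda_m$.
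\item[2)] For every $K$-uniformly log-concave probability measure $\nu$ on $\R^m$,
$K>0$, there is a mapping $T:\R^d\to\R^m$ with
$\|T\|_{Lip}\le e^{C/\eps^2}K^{-1/2}$ and $\mu\circ T^{-1}\le(1+e^{-d})\nu$.
\end{itemize}
\end{theorem}

\begin{remark}
It is enough to assume $\mathrm{Cov}(\mu)\ge\Id$, since then an affine contraction
makes $\mu$ isotropic. The error in 2) cannot be smaller than exponential. Indeed,
an $L$-Lipschitz image of the isotropic cube, $L\ge1$, lies in a ball of radius
$L\sqrt{3d}$, and the complement of such a ball has standard Gaussian measure at
least $e^{-CL^2d}$.
\end{remark}

For a log-concave density $f=e^{-V}$ we define the \emph{regularity radius}
$$
\rho_f(y)=\sup\bigl\{r\ge0:\ \delta_hV(y)\le1\ \text{ for all } |h|<r\bigr\},
$$
and we set $\rho_f(y)=0$ if $f(y)=0$. By convexity,
\begin{equation}\label{lin}
\delta_hV(y)\le |h|/\rho_f(y)\qquad\text{for } |h|<\rho_f(y).
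\end{equation}
The marginal of a density $g$ on a subspace $E$ is the function
$y\mapsto\int_{y+E^\perp}g$. Marginals of isotropic log-concave densities are
again isotropic and log-concave. Theorem \ref{mr} will be deduced from the
following estimate.

\begin{theorem}\label{reg}
Let $g$ be an isotropic log-concave density on $\R^d$, let $k$ be an integer with
$4\sqrt d\le k\le d/4$, and put $p=k^2/(4d)$. Then $g$ has a marginal $f$ of
dimension $d-2k$ such that
$$
f(y)\le C^d\rho_f(y)^p\qquad\text{for every } y .
$$
\end{theorem}

We now list the known facts that we need. Every isotropic log-concave density $f$
on $\R^n$ satisfies
\begin{equation}\label{slice}
\sup f\le C^n,
\end{equation}
\begin{equation}\label{ball}
f\ge c_0^{\,n}\quad\text{on } B(0,c_0),
\end{equation}
where $c_0\in(0,1)$ is absolute. The first bound is the slicing theorem \cite{KL}
combined with the inequality $\sup f\le e^nf(0)$ of \cite{Fr}. The second one is
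contained in \cite[Theorem 5.14]{LV}. We also have the standard tail bound
\begin{equation}\label{tail}
f(y)\ge e^{-s},\ \ s\ge n\quad\Longrightarrow\quad |y|\le Cs .
\end{equation}
To see it, put $t=1/(2s)$. By \eqref{slice} and log-concavity,
$f((1-t)w+ty)\ge cf(w)$ for all $w$. Hence the image of $f\,dw$ under
$w\mapsto(1-t)w+ty$ has density at most $Cf$, and so its barycenter $ty$ has norm
at most $C$.

Our main tool is the functional Busemann--Straus--Grinberg inequality of Dann,
Paouris and Pivovarov \cite[Theorem 1.2]{DPP}, who applied it to bound the size of
marginal densities. If $u\ge0$ is bounded and integrable on $\R^n$ and $F$ is a
uniformly distributed $k$-dimensional subspace, $1\le k<n$, then
\begin{equation}\label{dpp}
\E\Bigl(\int_Fu\Bigr)^n\le e^{n(n-k)/2}\,(\sup u)^{n-k}
\Bigl(\int_{\R^n}u\Bigr)^k .
\end{equation}
The constant in \cite{DPP} is $\omega_k^n/\omega_n^k$, where $\omega_n$ is the
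volume of the unit ball. Since $\Gamma(x+1)^{1/x}/x$ decreases, this constant is
at most $(n/k)^{nk/2}\le e^{n(n-k)/2}$.

Finally, the regularity radius varies slowly.

\begin{lemma}\label{slow}
If $\rho_f(z')\ge4r>0$ and $|z-z'|\le r$, then $\rho_f(z)\ge r$.
\end{lemma}

\begin{proof}
Subtract from $V$ a supporting affine function at $z'$. This does not change
second differences, and now $0\le V\le1$ on the open ball $B(z',4r)$. Hence
$\delta_{2h}V(z)\le2$ for $|h|<r$, and $\delta_hV(z)\le1$ by convexity.
\end{proof}

\section{$L^p$-estimates for marginals}

We denote by $\sigma$ the uniform probability measure on the unit sphere of the
space under consideration.

\begin{lemma}\label{key}
Let $\varphi$ be an integrable log-concave function on $\R^{k+1}$, $k\ge1$. For a
unit vector $\theta$ put
$$
\varphi_\theta(t)=\int_{t\theta+\theta^\perp}\varphi,\qquad
w_\theta(t)=\frac1{\varphi_\theta(t)^2}
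\int_\R\varphi_\theta(t+s)\varphi_\theta(t-s)\,ds .
$$
Then
$$
\int\!\!\int_{\{\varphi_\theta>0\}}
\frac{\varphi_\theta(t)^2}{w_\theta(t)^{k}}\,dt\,d\sigma(\theta)
\le C^k\int\varphi^2 .
$$
\end{lemma}

\begin{proof}
We may assume that the interior $\Omega$ of $\{\varphi>0\}$ is not empty. For
$z\in\Omega$ put
$$
K_z(h)=\varphi(z+h)\varphi(z-h),\qquad
a(z,\theta)=\int_{\theta^\perp}K_z,\qquad b(z)=\int_{\R^{k+1}}K_z>0 .
$$
Fix $t$ such that $H_t=\Omega\cap(t\theta+\theta^\perp)$ is not empty. The change
of variables $(z,h)\mapsto(z+h,z-h)$ shows that for every $s$
$$
\int_{H_t}\int_{s\theta+\theta^\perp}K_z(h)\,dh\,dz
=2^{-k}\varphi_\theta(t+s)\varphi_\theta(t-s).
$$
Taking $s=0$, and also integrating in $s$, we get
$$
\int_{H_t}a=2^{-k}\varphi_\theta(t)^2,\qquad
\int_{H_t}b=2^{-k}\varphi_\theta(t)^2w_\theta(t).
$$
By the H\"older inequality,
$$
2^{-k}\frac{\varphi_\theta(t)^2}{w_\theta(t)^k}
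=\frac{\bigl(\int_{H_t}a\bigr)^{k+1}}{\bigl(\int_{H_t}b\bigr)^k}
\le\int_{H_t}\frac{a(z,\theta)^{k+1}}{b(z)^k}\,dz .
$$
Log-concavity gives $\sup K_z=\varphi(z)^2$. So \eqref{dpp} with $n=k+1$ yields
$$
\int a(z,\theta)^{k+1}d\sigma(\theta)\le e^{(k+1)/2}\varphi(z)^2\,b(z)^k .
$$
It remains to integrate the previous inequality in $t$ and $\theta$.
\end{proof}

\begin{proposition}\label{lp}
Let $1\le k<d$. Every isotropic log-concave density $g$ on $\R^d$ has a marginal
$f$ of dimension $d-k$ such that
$$
\int_{\{f>0\}} f^2\rho_f^{-k}\le C^d .
$$
\end{proposition}

\begin{proof}
Let $E$ be a uniformly distributed subspace of dimension $n=d-k$, and let
$f=e^{-V}$ be the marginal on $E$. For $y$ in the interior of $\{f>0\}$ and a unit
vector $\theta\in E$ put
$$
w(y,\theta)=\int_\R e^{-\delta_{s\theta}V(y)}\,ds .
$$

Choose $\theta$ uniformly on the unit sphere of $E$, and let
$H=E^\perp+\R\theta$. By rotation invariance, given $H$, the vector $\theta$ is
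uniform on the unit sphere of $H$. For $y'\in H^\perp$ consider the function
$\varphi=g(y'+\cdot)$ on $H$. In the notation of Lemma \ref{key},
$\varphi_\theta(t)=f(y'+t\theta)$ and $w_\theta(t)=w(y'+t\theta,\theta)$. We apply
the lemma, integrate in $y'$ and average over $H$. Using \eqref{slice}, we get
\begin{equation}\label{avg}
\E\int_{\{f>0\}}f(y)^2\int w(y,\theta)^{-k}\,d\sigma(\theta)\,dy
\le C^k\int g^2\le C^d .
\end{equation}

Now fix $E$ and $y$. The set $\{h\in E:\delta_hV(y)\le1\}$ is a symmetric convex
neighborhood of the origin with inradius $\rho_f(y)$. Let $\|\cdot\|$ be its
Minkowski functional. By convexity $\delta_hV(y)\ge\|h\|$ whenever $\|h\|>1$, so
$w(y,\theta)\le3/\|\theta\|$. A supporting hyperplane at a nearest boundary point
gives a unit vector $\theta_0$ with
$\|\theta\|\ge\langle\theta,\theta_0\rangle/\rho_f(y)$ for all $\theta$. The cap
$$
\{\langle\theta,\theta_0\rangle\ge1/2\}=\{|\theta-\theta_0|\le1\}
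$$
has measure at least $3^{-n}$, because the sphere has a $1$-net of at most $3^n$
points. Therefore
$$
\int w(y,\theta)^{-k}\,d\sigma(\theta)\ge3^{-n}\bigl(6\rho_f(y)\bigr)^{-k},
$$
and the claim follows from \eqref{avg}.
\end{proof}

\section{Pointwise estimates}

\begin{proof}[Proof of Theorem \ref{reg}]
Put $n=d-k$. Let $f_1$ be the marginal given by Proposition \ref{lp}, regarded as
a density on $\R^n$, and write $\rho_1=\rho_{f_1}$. Note that $4\le p\le k/16$.

{\bf Step 1} (the exceptional sets). Let $r\in\{\frac12,\frac14,\dots\}$. Put
$a=r^{k/4}$ and
$$
Z_r=\{f_1\ge c_0^{\,n}a,\ \ \rho_1<4r\}.
$$
By Proposition \ref{lp} and the Chebyshev inequality,
\begin{equation}\label{volZ}
|Z_r|\le C^d(4r)^k(c_0^{\,n}a)^{-2}\le C^dr^{k/2}.
\end{equation}
By \eqref{tail}, the set $\{f_1\ge a\}$ lies in the ball $B(0,R)$ with
$R=Cd\log(1/r)$, and we may assume $R\ge2d$. Put $t=r/(R+1)$ and fix a $c_0t$-net
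$\mathcal N_r$ of this ball with at most $(3R/(c_0t))^n$ points. This number does
not exceed $N_r^{\,n}$, where $N_r=Cd^2/r^2$.

{\bf Step 2} (the choice of the fibers). Let $F\subset\R^n$ be a uniformly
distributed subspace of dimension $k$. We apply \eqref{dpp} to the indicator of
$Z_r-x$. By the Markov inequality, for fixed $r$ and $x$ the bound
$$
|Z_r\cap(x+F)|\le\frac{2N_r}{r}\,e^{n/2}\,|Z_r|^{k/n}
$$
fails with probability at most $(r/(2N_r))^n$. Since $\sum_r(r/2)^n<1$, we can fix
$F$ for which it holds for all dyadic $r$ and all $x\in\mathcal N_r$. Together
with \eqref{volZ} this gives
\begin{equation}\label{fiber}
|Z_r\cap(x+F)|\le C^dr^{2p-3}\le C^dr^p,\qquad x\in\mathcal N_r .
\end{equation}
Let $E$ be the orthogonal complement of $F$ in $\R^n$, and let $f=e^{-V}$ be the
marginal of $f_1$ on $E$. It is a marginal of $g$ of dimension $d-2k$.

{\bf Step 3} (all fibers). We claim that for every $y\in E$ and every dyadic
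$r\le1/2$
\begin{equation}\label{bad}
\int_{(y+F)\cap\{\rho_1<r\}}f_1\le C_1^{\,d}\,r^p ,
\end{equation}
where $C_1$ is absolute. We treat the sets $\{f_1<a\}$ and $\{f_1\ge a\}$
separately.

Since $\sqrt{f_1(z)f_1(0)}\le f_1(z/2)$, the bounds \eqref{ball} and \eqref{slice}
give
$$
\int_{(y+F)\cap\{f_1<a\}}f_1\le\sqrt a\int_{y+F}\sqrt{f_1}
\le\sqrt a\;C^d\,2^kf(y/2)\le C^dr^{k/8}\le C^dr^p .
$$

Next let $A=(y+F)\cap\{f_1\ge a,\ \rho_1<r\}$, and suppose that $A$ is not empty.
Then $|y|\le R$. So there are $x\in\mathcal N_r$ and $u$ with $|u|\le c_0$ such
that $x=(1-t)y+tu$. The homothety
$$
z\mapsto z'=(1-t)z+tu
$$
maps $y+F$ onto $x+F$. If $z\in A$, then $f_1(z')\ge c_0^{\,n}a$ by log-concavity
and \eqref{ball}. Also $|z'-z|\le t(R+1)=r$, so $\rho_1(z')<4r$ by Lemma
\ref{slow}. Thus the homothety maps $A$ into $Z_r\cap(x+F)$. By \eqref{fiber},
$$
|A|\le(1-t)^{-k}C^dr^p\le2C^dr^p .
$$
Since $f_1\le C^d$, this proves \eqref{bad}.

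{\bf Step 4} (conclusion). Suppose that $f(y)\ge2C_1^dr^p$. For $h\in E$ with
$|h|<r$, the Cauchy inequality and \eqref{bad} give
$$
\sqrt{f(y+h)f(y-h)}\ge\int_{(y+F)\cap\{\rho_1\ge r\}}\sqrt{f_1(z+h)f_1(z-h)}\,dz
\ge\frac{f(y)}{2\sqrt e}.
$$
Hence $\delta_hV(y)\le3$, and $\rho_f(y)\ge r/3$ by convexity. In other words,
$f(y)<2C_1^dr^p$ for every dyadic $r$ with $3\rho_f(y)<r\le1/2$. This proves the
theorem at the points where $\rho_f(y)<1/6$. At the other points it follows from
\eqref{slice}.
\end{proof}

\section{The heat flow and the contraction theorem}

Theorem \ref{reg} bounds second differences, but it does not bound $D^2V$. The
next lemma shows that this is enough for the heat flow. It uses averaged
increments of the potential, as does the transportation argument of
\cite[Section 4]{Kol}, together with a variance bound of
Hammersley--Chapman--Robbins type. For related estimates under Lipschitz or
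H\"older assumptions see \cite{FMS}, \cite{BP}, \cite{St}.

Let $\gamma_t$ be the centered Gaussian density with covariance $t\cdot\Id$. We
call a function $G>0$ on $\R^m$ \emph{admissible} if it is bounded and measurable,
$|\log G|$ grows at most quadratically, and
\begin{equation}\label{adm}
\sqrt{G(x+h)G(x-h)}\ge e^{-\sqrt{|h|}}\,G(x),\qquad x\in\R^m,\ |h|\le1 .
\end{equation}
We write $G_t=G*\gamma_t$.

\begin{lemma}\label{heat}
If $G$ is admissible, then $-D^2\log G_t\le3t^{-6/7}\cdot\Id$ for $0<t\le1$.
\end{lemma}

\begin{proof}
Fix $x$ and a unit vector $e$. Let $u=e^{-U}$ be the probability density
proportional to $G(y)\gamma_t(x-y)$, and let $S$ be the variance of
$\langle y,e\rangle$ under $u$. Differentiation gives
\begin{equation}\label{var}
-\partial_{ee}\log G_t(x)=\frac1t-\frac S{t^2}.
\end{equation}
Take $0<s\le1$ and put $v(y)=u(y+se)$. The logarithmic mean does not exceed the
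arithmetic mean, so \eqref{adm} implies
$$
2\int\frac{(u-v)^2}{u+v}\le\int(u-v)\log\frac uv=\int u\;\delta_{se}U
\le\frac{s^2}t+2\sqrt s .
$$
Choose the constant $b$ so that $\ell(y)=\langle y,e\rangle-b$ has mean $s/2$
under $u$. It then has mean $-s/2$ under $v$. By the Cauchy inequality,
$$
s^2=\Bigl(\int\ell\,(u-v)\Bigr)^2\le\int\ell^2(u+v)\int\frac{(u-v)^2}{u+v}
\le\Bigl(S+\frac{s^2}4\Bigr)\Bigl(\frac{s^2}t+2\sqrt s\Bigr).
$$
Hence
$$
S+\frac{s^2}4\ge\frac t{1+2ts^{-3/2}}\ge t-2t^2s^{-3/2}.
$$
So \eqref{var} is at most $2s^{-3/2}+s^2/(4t^2)$. Take $s=t^{4/7}$.
\end{proof}

The following construction is that of Kim and Milman \cite{KM}, run forward in
time as in \cite{MS}.

\begin{lemma}\label{flow}
Let $G$ be admissible.
\begin{itemize}
\item[1)] If $G$ is $\Z^m$-periodic and is a probability density on the torus
$\R^m/\Z^m$, then a $C$-Lipschitz mapping from the torus to $[0,1]^m$ sends
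$G\,dx$ onto $\lambda_m$.
\item[2)] If $G$ is a probability density on $\R^m$ with finite second moment and
$\nu$ is $K$-uniformly log-concave, then a $CK^{-1/2}$-Lipschitz mapping sends
$G\,dx$ onto $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
The smooth vector field $b_t=-\frac12\nabla\log G_t$, $t>0$, satisfies
$\partial_tG_t+\mathrm{div}(G_tb_t)=0$. Suppose that
$-D^2\log G_t\le\Lambda(t)\cdot\Id$, where $\Lambda$ is locally bounded. This
one-sided bound shows that the forward flow $S_{s,t}$ of $b$ exists for
$0<s<t<\infty$, and that
\begin{equation}\label{gron}
\|S_{s,t}\|_{Lip}\le\exp\Bigl(\frac12\int_s^t\Lambda\Bigr).
\end{equation}
The mapping $S_{s,t}$ is injective, and $G_t(S_{s,t})\det DS_{s,t}=G_s$ by the
Liouville formula. So it sends $G_s\,dx$ onto $G_t\,dx$. In the periodic case it
commutes with integer translations, and the same statements hold on the torus. By
Lemma \ref{heat} we can take $\Lambda(t)=3t^{-6/7}$ on $(0,1]$.

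1) The heat kernel of the torus is $P_t(x)=\prod_i\vartheta_t(x_i)$, where
$$
\vartheta_t(x)=1+2\sum_{j\ge1}e^{-2\pi^2j^2t}\cos2\pi jx .
$$
For $t\ge1$ this series gives
\begin{equation}\label{theta}
\tfrac12\le\vartheta_t\le2,\qquad |(\log\vartheta_t)''|\le e^{-t}.
\end{equation}
Thus $P_t(x-y)\exp(e^{-t}|x|^2/2)$ is log-convex in $x$ for every $y$. Mixtures of
log-convex functions are log-convex, so we can take $\Lambda(t)=e^{-t}$ for $t>1$.
Hence \eqref{gron} is bounded by an absolute constant. Moreover, $G_s\to G$ in
$L^1$ as $s\to0$, and $G_t\to1$ as $t\to\infty$. By the Arzel\`a--Ascoli theorem,
a subsequence of $S_{1/j,j}$ converges uniformly on the torus to a $C$-Lipschitz
mapping which sends $G\,dx$ onto the uniform measure. It remains to apply
$x\mapsto2\,\mathrm{dist}(x,\Z)$ in every coordinate.

2) The mappings $S_{s,1}$ are $C$-Lipschitz and send $G_s\,dx$ onto the fixed
measure $G_1\,dx$. Since $G_s\to G$ in $L^1$, the points $S_{s,1}(0)$ stay bounded
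as $s\to0$. A locally uniform limit along a subsequence sends $G\,dx$ onto
$G_1\,dx$. By \eqref{var}, $-D^2\log G_1\le\Id$. So by \eqref{caf} (see also
\cite[Corollary 6.2]{Kol}) the optimal transportation of $G_1\,dx$ onto $\nu$ is
$K^{-1/2}$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr}]
Put $k=\lfloor\eps d/2\rfloor$. Then $4\sqrt d\le\eps d/4\le k\le d/4$, and
$p=k^2/(4d)\ge\eps^2d/64\ge4$. Since $d-2k\ge(1-\eps)d$, it suffices to construct
both mappings for $m=d-2k$. Smaller dimensions are obtained by dropping
coordinates, where in 2) we first multiply $\nu$ by a Gaussian measure with
covariance $K^{-1}\Id$. Let $f$ be the marginal from Theorem \ref{reg}, and let
$P:\R^d\to\R^m$ be the corresponding orthogonal projection.

{\bf Step 1} (a smooth majorant for the tails). Consider the probability density
$$
\psi(y)=2^{-m}\int f\Bigl(\frac{y+w}2\Bigr)\gamma_1(w)\,dw .
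$$
By log-concavity, $\psi(y)\ge2^{-m}\sqrt{f(y)}\int\sqrt f\,\gamma_1$. By
\eqref{slice}, the Jensen inequality and isotropy,
$$
\int\sqrt f\,\gamma_1\ge C^{-m}\int f\gamma_1\ge C^{-m}(2\pi e)^{-m/2}.
$$
Hence
\begin{equation}\label{sqrt}
\sqrt f\le C^d\psi .
\end{equation}
Together with Theorem \ref{reg} this gives $f\le C_2^{\,d}\rho_f^{p/2}\psi$, where
$C_2\ge1$ is absolute. Define $r\in(0,1)$ by
$$
C_2^{\,d}\,(2r)^{p/2}=e^{-6d}.
$$
Then $1/r\le e^{C/\eps^2}$.

Let $0<|h|\le1$ and $\tau=\sqrt{|h|}$. If $\rho_f(y)\ge2r\tau$, then \eqref{lin}
gives
$$
\sqrt{f(y+rh)f(y-rh)}\ge e^{-\tau/4}f(y).
$$
Otherwise $f(y)\le\tau e^{-6d}\psi(y)$. So the rescaled densities
$\tilde f(x)=r^mf(rx)$ and $\tilde\psi(x)=r^m\psi(rx)$ satisfy, at every point,
\begin{equation}\label{star}
\sqrt{\tilde f(x+h)\tilde f(x-h)}
\ge\Bigl(1-\frac\tau4\Bigr)\tilde f(x)-\tau e^{-6d}\,\tilde\psi(x).
\end{equation}
The linear mapping $P/r$ sends $\mu$ onto $\tilde f\,dx$.

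{\bf Step 2} (uniformly log-concave targets). The density $\tilde\psi$ is a
mixture of translates of $\gamma_{1/r^2}$. By the Cauchy inequality,
$$
\sqrt{\tilde\psi(x+h)\tilde\psi(x-h)}\ge e^{-r^2|h|^2/2}\,\tilde\psi(x)
\ge\Bigl(1-\frac\tau2\Bigr)\tilde\psi(x).
$$
Put $G=\tilde f+e^{-3d}\tilde\psi$. The Cauchy inequality and \eqref{star} give
$$
\sqrt{G(x+h)G(x-h)}\ge\Bigl(1-\frac\tau2-\tau e^{-3d}\Bigr)G(x)
\ge\Bigl(1-\frac{3\tau}5\Bigr)G(x)\ge e^{-\tau}G(x).
$$
The function $G$ is bounded and dominates a multiple of $e^{-|x|^2}$, so it is
admissible. By Lemma \ref{flow}, a $CK^{-1/2}$-Lipschitz mapping $S$ sends
$(1+e^{-3d})^{-1}G\,dx$ onto $\nu$. Since $\tilde f\le G$, the mapping
$T=S\circ(P/r)$ satisfies $\mu\circ T^{-1}\le(1+e^{-3d})\nu$. This proves 2).

{\bf Step 3} (the cube). For $u\ge0$ write $u^\circ(x)=\sum_{q\in\Z^m}u(x+q)$. By
\eqref{theta}, $2^{-m}\le\tilde\psi^\circ\le2^m$. By \eqref{slice} and
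\eqref{sqrt}, $\tilde f\le C^d\tilde\psi$, so $\tilde f^\circ$ is bounded. By the
Cauchy inequality, \eqref{adm} and \eqref{star} survive periodization. Thus
$U=-\log G^\circ$ is bounded and periodic, and $\delta_hU\le2$ for $|h|\le1$. Also
$\inf U\le0$, because the mean of $G^\circ$ exceeds $1$.

We claim that $U\le d$. Choose $x_0$ with $U(x_0)\le\inf U+1$, and put
$l=\lceil\sqrt m/2\rceil$. Modulo $\Z^m$, every point has the form $x_0+lh$ with
$|h|\le1$. The numbers $U_i=U(x_0+ih)$ satisfy $U_0-U_{-1}\le1$, and hence
$U_i-U_{i-1}\le1+2i$ for $i\ge0$. Therefore
$$
U_l\le\inf U+(l+1)^2\le d,
$$
which proves the claim.

So $G^\circ\ge e^{-d}$, while $e^{-3d}\tilde\psi^\circ\le e^{-2d}$. Consequently,
$$
\tilde f^\circ\ge e^{-d}-e^{-2d}\ge e^{-2d}\ge e^{-3d}\tilde\psi^\circ
$$
at every point. This lower bound absorbs the error term in the periodized
inequality \eqref{star}:
$$
\sqrt{\tilde f^\circ(x+h)\tilde f^\circ(x-h)}
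\ge\Bigl(1-\frac\tau4-\tau e^{-3d}\Bigr)\tilde f^\circ(x)
\ge e^{-\tau}\tilde f^\circ(x).
$$
Thus $\tilde f^\circ$ itself is admissible. It is exactly the density of the image
of $\mu$ under the mapping $x\mapsto Px/r \bmod\Z^m$, which is $(1/r)$-Lipschitz.
The first part of Lemma \ref{flow} completes the proof of 1).
\end{proof}

\section{Sobolev estimates and transportation inequalities}

Theorem \ref{reg} also makes Kolesnikov's inequality \eqref{kol} applicable, after
one projection, to an arbitrary log-concave source. In this statement the mapping
from the marginal is the optimal one and there is no error term.

\begin{corollary}
Let $\eps$, $d$ and $\mu$ be as in Theorem \ref{mr}. Then $\mu$ has a marginal
$\mu'$ of some dimension $m\ge(1-\eps)d$ with
$\mathcal I_{\mu'}\le e^{C/\eps^2}m$. Hence the optimal transportation
$\nabla\Phi$ of $\mu'$ onto any $K$-uniformly log-concave measure satisfies
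$$
K\int\|D^2\Phi\|_{HS}^2\,d\mu'\le e^{C/\eps^2}\,m .
$$
\end{corollary}

\begin{proof}
Let $f=e^{-V}$ be the marginal used in Section 6, and write $\rho=\rho_f$. Since
$\rho$ does not exceed the distance to the boundary of $\{f>0\}$, Theorem
\ref{reg} shows that $f$ is continuous on $\R^m$. So it is absolutely continuous
on lines.

Restrict $f$, $V$ and $\rho$ to a line which meets $\{f>0\}$. Let $f(t)>0$ and
$|s-t|\le\rho(t)/8$. By Lemma \ref{slow}, $\rho(t)/4\le\rho(s)\le4\rho(t)$. Also
$f(s)+f(2t-s)\ge f(t)$. Integrating in $s$, we get
$$
f(t)\le32\int_{\{s:\,|s-t|\le\rho(s)/2\}}\frac{f(s)}{\rho(s)}\,ds .
$$
Up to an affine function, $0\le V\le1$ within distance $\rho(s)$ of $s$. So the
measure $V''$ gives mass at most $4/\rho(s)$ to the interval $|t-s|\le\rho(s)/2$.
We now integrate by parts. The boundary terms are nonpositive, because $V$ tends
to $+\infty$ at both ends of its domain. This gives
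$$
\int(V')^2f\,dt\le\int f\,V''(dt)\le128\int\frac f{\rho^2}\,ds .
$$
Integrating over parallel lines and summing over the coordinate directions, we
obtain $\mathcal I_{\mu'}\le128\,m\int f\rho^{-2}$. Finally, by Theorem \ref{reg},
the Jensen inequality and \eqref{sqrt},
$$
\int f\rho^{-2}\le C^{d/p}\int f^{1-2/p}
\le C^{d/p}\Bigl(\int\sqrt f\Bigr)^{4/p}\le e^{C/\eps^2}.
$$
The last assertion now follows from \eqref{kol}, which is
\cite[Theorem 3.1]{Kol}.
\end{proof}

The exactness in \eqref{main} allows us to lift every configuration of measures or
functions from the cube to $\mu$. For a probability density $u$ with respect to
$\mu$ write $\mathrm{Ent}_\mu u=\int u\log u\,d\mu$ and
$\mathrm I_\mu u=\int|\nabla u|^2/u\,d\mu$. Let $\Lambda_j(\mu)$, $j\ge0$, be the
min-max values of the quotient $\int|\nabla u|^2d\mu/\int u^2d\mu$. For a convex
body these are the Neumann eigenvalues.

\begin{corollary}
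Let $T$ be the mapping from the first part of Theorem \ref{mr}, and let
$L=\|T\|_{Lip}$. For all smooth positive probability densities $u,v$ on $[0,1]^m$,
$$
\mathrm{Ent}_\mu(u\circ T)=\mathrm{Ent}_{\lambda_m}u,\qquad
\mathrm I_\mu(u\circ T)\le L^2\,\mathrm I_{\lambda_m}u,
$$
$$
W_2(u\cdot\lambda_m,\,v\cdot\lambda_m)
\le L\,W_2\bigl((u\circ T)\cdot\mu,\,(v\circ T)\cdot\mu\bigr).
$$
In addition, $\Lambda_j(\mu)\le L^2\Lambda_j(\lambda_m)$ for every $j$.
\end{corollary}

\begin{proof}
The mapping $T$ sends $(u\circ T)\cdot\mu$ onto $u\cdot\lambda_m$, and
$|\nabla(u\circ T)|\le L\,|\nabla u|\circ T$ almost everywhere. This gives the
first three relations. The last one is the contraction principle of E.~Milman
\cite{Mil}: composition with $T$ is an isometry of $L^2(\lambda_m)$ into
$L^2(\mu)$ which multiplies the energy by at most $L^2$.
\end{proof}

\end{document}
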